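# Liouville Markov chains on non-amenable groups and quasi-isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a bounded degree graph quasi-isometric to a non-amenable group need not have non-constant bounded harmonic functions. The group $F_2\times H$ is quasi-isometric to a Liouville graph if and only if $H$ has exponential growth. Further examples are the cocompact lattices in $PGL_n(\mathbb Q_p)$, $n\ge3$, which have property (T). We also prove that a symmetric space of non-compact type has a Liouville metric in its bi-Lipschitz class exactly when its rank is at least two.

## 1. Introduction

Bounded harmonic functions have been central to the study of random walks on groups since the work of Furstenberg [Fur63]. A graph, manifold or Markov chain is called *Liouville* if all its bounded harmonic functions are constant. One of the basic theorems of the subject is that no Cayley graph of a non-amenable group is Liouville, see [KV83]. (In this paper groups are finitely generated, and graphs are connected and have bounded degree.)

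The hypothesis of that theorem is invariant under quasi-isometries, while its proof relies on the group action. This leads to the following question.

> Does every graph quasi-isometric to a non-amenable group carry a non-constant bounded harmonic function?

To the best of our recollection the question goes back to Benjamini and Kozma [BK10], see also [Ben13], and we know of no earlier answer. Our main goal is to show that the answer is no. The counterexamples include:

- $F_2\times F_2$, and more generally $F_2\times H$ for any $H$ of exponential growth,
- the simple groups of Burger and Mozes [BM00],
- cocompact lattices in $PGL_n(\mathbb Q_p)$ for $n\ge 3$.

By a *thickening* of a graph we mean a graph on the same vertex set obtained by adding edges of bounded length and bounded multiplicity. Subdividing all edges removes multiple edges and affects neither the quasi-isometry type nor the Liouville property.

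**Theorem 1.1.** *Let $G$ be a group quasi-isometric either to $F_2\times H$, where $H$ has exponential growth, or to the Bruhat–Tits building of $PGL_n(k)$, where $n\geq3$ and $k$ is a non-archimedean local field. Then every Cayley graph of $G$ has a Liouville thickening.*

Our starting point is an idea of Goldsborough and Sisto [GS21]. Random walks cannot be transported by quasi-isometries, but the larger class of *tame Markov chains* can, because quasi-isometries between non-amenable spaces can be made bijective. We use this to leave $G$ for a model space with a large compact group of symmetries. We build a chain there and push it forward to $G$.

Pushing forward in the opposite direction, and adapting their estimate for edge groups of subexponential growth, we find that the condition on $H$ is sharp.

**Theorem 1.2.** *For a group $G$ quasi-isometric to $F_2\times H$, the following are equivalent:*

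1. *$H$ has exponential growth;*
2. *$G$ is quasi-isometric to a Liouville graph;*
3. *$G$ carries a Liouville tame Markov chain.*

The construction also has a continuous version.

**Theorem 1.3.** *A symmetric space of non-compact type carries a smooth Liouville Riemannian metric bi-Lipschitz equivalent to the symmetric one if and only if its rank is at least $2$.*

### Literature on the Liouville property and quasi-isometries

T. Lyons [Lyo87] showed that the Liouville property of graphs and manifolds is not a quasi-isometry invariant, and Benjamini [Ben91] gave examples of polynomial growth. The idea of steering a walk by a bounded change of conductances comes from these papers. Non-amenable Liouville manifolds and graphs were constructed in [BC96] and [BK10]. In all these cases the space is built for the purpose, whereas here its quasi-isometry type is prescribed.

In the positive direction, Ancona [Anc87] showed that bounded harmonic functions in pinched negative curvature survive uniformly elliptic perturbations. Gournay [Gou15] showed that the question has a positive answer for groups with non-zero first reduced $\ell^p$-cohomology, such as non-elementary hyperbolic groups. Linear progress for tame Markov chains is proved for several classes of hyperbolic-like groups in [GS21], and for quasi-homogeneous ones on further groups in [GHPS23].

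### Traps

By adding edges of bounded length, we confine the walk near a thin subset of the model space. Consider the product of a rooted tree $T$ with $H$. In one thickening the walk keeps returning to $T\times\{1\}$, and so it forgets its $H$-coordinate. In another it keeps returning to $\{\text{root}\}\times H$, and so it forgets its $T$-coordinate. We alternate between the two on larger and larger annuli. The symmetries of $T$ ensure that information is not simply passed back and forth between the coordinates.

Symmetry is essential to our proof, and we cannot answer the following.

**Question 1.4.** Is every product of two non-amenable groups quasi-isometric to a Liouville graph? What about cocompact lattices in $SL_3(\mathbb R)$?

Theorem 1.3 does not settle the second part, as the Liouville property need not pass to discretisations.

### 1.1. Outline of the paper

Section 2 contains preliminaries on Markov chains. In Section 3 we state a general criterion, Theorem 3.4, and describe the model spaces. We construct traps in Section 4 and combine them in Section 5 to prove the criterion. In Section 6 we deduce the theorems above.

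## 2. Tame Markov chains

### 2.1. Basic definitions

We identify a graph $X$ with its vertex set, endowed with the path metric $d$. Graphs have no loops, and $\mathbb N$ contains $0$. We call $X$ *non-amenable* if the number of edges leaving a finite set is bounded below by a fixed positive multiple of its cardinality. This is a quasi-isometry invariant.

We write $(w^x_n)$ for a Markov chain on $X$ started at $x$. A function $u$ is *harmonic* if $u(x)=\mathbb E[u(w_1^x)]$ for all $x$. If $u$ is also bounded, then $u(w^x_n)$ converges almost surely, and the limit has expectation $u(x)$.

**Definition 2.1** ([GS21, Definition 2.5], stated for graphs). A Markov chain on $X$ is *tame* if it satisfies the following.

1. **(Bounded jumps)** There is $R$ such that $d(x,w_1^x)\le R$ for all $x$.
2. **(Non-amenability)** There are $A>0$ and $\rho<1$ such that $\mathbb P[w^x_n=y]\le A\rho^n$ for all $x,y,n$.
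3. **(Irreducibility)** For each $r$ there are $\epsilon,k>0$ such that, whenever $d(x,y)\le r$, we have $\mathbb P[w^x_j=y]\ge\epsilon$ for some $j\le k$.

A *weight* on $X$ is a bounded symmetric function $c:X\times X\to\mathbb N$ which is positive on adjacent pairs, and which vanishes on the diagonal and on pairs at sufficiently large distance. We think of $c(x,y)$ as a number of edges. Set $c(x)=\sum_y c(x,y)$. The *chain of $c$* is the simple random walk on the resulting graph, with transition probabilities $P(x,y)=c(x,y)/c(x)$.

We will use Cheeger's inequality in the following form [Woe00, Theorem 10.3]. Suppose that symmetric non-negative conductances $c$, not necessarily integer, satisfy
$$\sum_{x\in A}c(x)\le C\sum_{x\in A,\ y\notin A}c(x,y)\quad\text{for all finite }A.$$
Then $P$ has norm $\rho<1$ on the $\ell^2$-space of the measure $c(\cdot)$.

Note that if a transition operator has norm at most $\rho$ on $\ell^2(m)$, then
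$$P^n(x,y)\le\rho^n\sqrt{m(y)/m(x)}.\tag{1}$$
Hence the chain of any weight on a non-amenable graph is tame, and in particular transient.

### 2.2. Push-forwards

Given a bijection $f:X\to X'$, the *push-forward* of a chain on $X$ has transition probabilities $P(f^{-1}(x),f^{-1}(y))$.

**Lemma 2.2** (cf. [GS21, Lemma 2.8]). *If $X$ and $X'$ are quasi-isometric non-amenable graphs, then there is a bijective quasi-isometry $f:X\to X'$. Pushing forward by $f$ preserves tameness and the Liouville property.*

*Proof.* The first statement is a theorem of Whyte [Why99]. Both $f$ and $f^{-1}$ send pairs at bounded distance to pairs at bounded distance, so the conditions of Definition 2.1 are preserved. A function $u$ is harmonic for the push-forward exactly when $u\circ f$ is harmonic for the original chain. ∎

### 2.3. Unavoidable sets

Fix a basepoint $o\in X$.

**Definition 2.3.** A sequence of subsets $(A_n)$ with $d(o,A_n)\to\infty$ is *unavoidable*, with constant $\delta>0$, if
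$$\liminf_{n\to\infty}\mathbb P[w^x\text{ hits }A_n]\ge\delta\quad\text{for all }x\in X.$$

Subsequences of unavoidable sequences are unavoidable.

**Lemma 2.4.** *The following hold for a transient Markov chain, from any starting point.*

1. *If $(A_n)$ is unavoidable, then almost surely the chain hits infinitely many $A_n$.*
2. *If $\inf_x\mathbb P[w^x\text{ hits }Y]>0$, then almost surely the chain visits $Y$ at arbitrarily large times. In particular, $(Y\setminus B(o,n))_n$ is unavoidable.*

*Proof.* In both cases the event $\mathcal E$ in question is shift-invariant. By the reverse Fatou lemma, its probability is at least some $\delta>0$ independent of the starting point. Therefore $\mathbb P[\mathcal E\mid w_0,\dots,w_n]\ge\delta$ for all $n$. By Lévy's zero-one law these conditional probabilities converge to the indicator of $\mathcal E$, so $\mathcal E$ holds almost surely. The last assertion follows from transience. ∎

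## 3. Our assumption

Let $X$ be a non-amenable graph, and let $K$ be a compact group acting continuously on $X$ by automorphisms and fixing a vertex $o$. All $K$-orbits are then finite.

Given $R_0\ge1$, the *background weight* $c_0$ is equal to $1$ on pairs with $0<d(x,y)\le R_0$, and to $0$ on all other pairs.

**Definition 3.1.** Suppose that the $K$-orbits are indexed bijectively as $O(a,z)$, where $a\in\mathbb N$ and $z$ ranges over a graph $Z$ with basepoint $z_0$. Suppose also that:

1. orbits whose indices are adjacent in the product graph $\mathbb N\times Z$ contain adjacent vertices;
2. adjacent vertices of $X$ have indices at uniformly bounded distance;
3. $\inf_{a,z}|O(a+j,z)|/|O(a,z)|\to\infty$ as $j\to\infty$.

Then we call $Y=\bigcup_a O(a,z_0)$ a *spine*.

**Definition 3.2.** A subset $Y\subseteq X$ is a *trap* if for every $R_0$ there is a $K$-invariant weight $c\ge c_0$ whose chain satisfies $\inf_x\mathbb P[w^x\text{ hits }Y]>0$.

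**Assumption 3.3.** *There are a spine $Y$ and a trap $Y'$ such that, for all $y\in Y$ and $y'\in Y'$, the stabilisers $K_y$ and $K_{y'}$ generate $K$.*

**Theorem 3.4.** *Under Assumption 3.3, for every $R_0$ there is a weight $c\ge c_0$ whose chain is Liouville.*

We now verify the assumption for our model spaces, using two propositions proved in Section 4.

### 3.1. Products

Let $T$ be the rooted binary tree, which is quasi-isometric to $F_2$, and write $|t|$ for the distance from $t$ to the root. We identify a group $H$ with one of its Cayley graphs.

**Lemma 3.5.** *If $H$ has exponential growth, then $X=T\times H$ and $K=\operatorname{Aut}(T)$ satisfy Assumption 3.3.*

*Proof.* The graph $X$ is non-amenable because $T$ is. The orbits are $O(a,h)=\{t:|t|=a\}\times\{h\}$, of size $2^a$, so $T\times\{1\}$ is a spine. The set $\{\text{root}\}\times H$ is fixed pointwise by $K$, and it is a trap by Proposition 4.3. ∎

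### 3.2. Buildings

Let $k$ be a non-archimedean local field with ring of integers $\mathcal O$, uniformiser $\varpi$ and residue field $\mathbb F_q$. Let $X$ be the 1-skeleton of the building of $PGL_n(k)$, which is a non-amenable graph. Its vertices are the homothety classes of $\mathcal O$-lattices in $k^n$. Two vertices are adjacent if they have representatives with $\varpi\Lambda\subsetneq\Lambda'\subsetneq\Lambda$. Let $o=[\mathcal O^n]$ and $K=GL_n(\mathcal O)$.

**Lemma 3.6.** *If $n\ge3$, then $X$ and $K$ satisfy Assumption 3.3.*

*Proof.* By the Cartan decomposition, the orbits are indexed by $(a_1,\dots,a_{n-1})\in\mathbb N^{n-1}$, with representatives
$$\textstyle\bigoplus_i\varpi^{a_1+\dots+a_{i-1}}\mathcal Oe_i.$$
The size of such an orbit is $q^{\sum i(n-i)a_i}$ up to a bounded factor [Mac95, Chapter V, §2]. Increasing one $a_i$ by $1$ gives an adjacent representative. Passing to an adjacent vertex changes each $a_i$ by at most $1$, since elementary divisors are monotone under inclusion.

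Each coordinate axis therefore gives a spine. Let $Y$ and $Y'$ be those given by the first and last axes. By Proposition 4.1, $Y'$ is a trap.

A vertex of $Y$ is fixed by the stabiliser $K_\ell$ of some line $\ell\subset k^n$, and a vertex of $Y'$ is fixed by the stabiliser $K_\Pi$ of some hyperplane $\Pi$. It remains to show that $\Gamma=\langle K_\ell,K_\Pi\rangle$ is all of $K$.

Call two lines *transverse* if their reductions modulo $\varpi$ are distinct. Primitive vectors on two transverse lines extend to a basis of $\mathcal O^n$, so $K_\ell$ is transitive on the lines transverse to $\ell$. The group $K_\Pi$ surjects onto a hyperplane stabiliser in $GL_n(\mathbb F_q)$, which fixes no line because $n\geq3$. Thus $\Gamma\ell$ contains a line $\ell'$ transverse to $\ell$.

Since $\Gamma$ contains $K_\ell$ and its conjugate $K_{\ell'}$, the orbit $\Gamma\ell$ contains all lines transverse to $\ell$ or to $\ell'$, that is, all lines. As $\Gamma\supseteq K_\ell$, we get $\Gamma=K$. ∎

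## 4. Geometric arguments

Throughout this section $R_0$ is fixed.

### 4.1. Spines are traps

We join each orbit to a much larger one lying closer to the spine. Because of the difference in size, the walk tends to cross the new edges in that direction.

**Proposition 4.1.** *Let $Y=\bigcup_aO(a,z_0)$ be a spine. Then there is a $K$-invariant weight $c\ge c_0$ for which the sequence $(O(n,z_0))_n$ is unavoidable. In particular, $Y$ is a trap.*

*Proof.* Let $D$ bound the degrees of $X$ and $Z$. If two orbits contain adjacent vertices, then every vertex of either one has a neighbour in the other, so their sizes differ by a factor of at most $D$.

Fix $j$ such that $|O(a+j,z)|\ge2D^2|O(a,z)|$ for all $a,z$. For $z\ne z_0$, choose a neighbour $z^-$ closer to $z_0$, and set $\sigma(a,z)=(a+j,z^-)$. The map $\sigma$ is at most $D$-to-one, and
$$|O(\sigma(a,z))|\ge2D\,|O(a,z)|.\tag{2}$$

All vertices of $O(a,z)$ have the same number $m(a,z)\geq 1$ of vertices of $O(\sigma(a,z))$ within distance $j+1$. These numbers are uniformly bounded, and we let $N$ be a large common multiple of them. Define $c$ by adding $N/m(a,z)$ to $c_0$, symmetrically, on each pair in $O(a,z)\times O(\sigma(a,z))$ at distance at most $j+1$.

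For $x\in O(a,z)$, set $W(x)=d_Z(z,z_0)$. This is a Lipschitz function which vanishes exactly on $Y$.

**Claim 1.** *If $N$ is large, there is $\eta>0$ such that $\mathbb E[W(w_1^x)]\le W(x)-\eta$ for all $x\notin Y$.*

*Proof of Claim 1.* Let $x\in O(a,z)$. The new edges from $x$ to $O(\sigma(a,z))$ have total weight $N$, and each of them decreases $W$ by $1$.

If $\sigma(a',z')=(a,z)$, the new edges between $O(a',z')$ and $O(a,z)$ have total weight $N|O(a',z')|$. This is shared equally among the vertices of $O(a,z)$, so by (2) the share of $x$ is at most $N/(2D)$. Hence the remaining new edges at $x$ have total weight at most $N/2$, and each of them increases $W$ by $1$.

The contribution of $c_0$ is bounded by some $C$ independent of $N$, and so
$$\sum_yc(x,y)\big(W(y)-W(x)\big)\le-N/2+C.$$
Any $N>2C$ works. ∎

The increments of $W$ are bounded. By Claim 1, there are therefore $s>0$ and $\kappa<1$ with $\mathbb E[e^{sW(w^x_1)}]\le\kappa e^{sW(x)}$ for $x\notin Y$. Iterating, we get
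$$\mathbb P[w^x_0,\dots,w^x_n\notin Y]\le\kappa^ne^{sW(x)}.$$
Thus $Y$ is hit almost surely, and the return times to $Y$ have uniform exponential tails.

Let $O(a_0,z_0),O(a_1,z_0),\dots$ be the orbits containing the successive visits to $Y$. By transience, $a_k\to\infty$. Since the index $a$ changes by a bounded amount at each step, there is $C_1$ such that
$$\mathbb P[a_{k+1}-a_k\ge i\mid\text{the path up to the $k$-th visit}]\le C_1e^{-i/C_1}.\tag{3}$$

Let $\rho<1$ be the norm of the transition operator $P$.

**Claim 2.** *The expected number of visits to any orbit $O$ is at most $1/(1-\rho)$.*

*Proof of Claim 2.* By the strong Markov property we may start at some $x\in O$. The probability $\mathbb P[w_t^x\in O]$ does not depend on the choice of $x\in O$, so it equals $\langle 1_O,P^t1_O\rangle/\langle1_O,1_O\rangle\le\rho^t$. Now sum over $t$. ∎

Suppose that $a_0<n-r$ and that no $a_k$ lies in $[n-r,n]$. Then for some $k$ and some $i>r$ we have $a_k=n-i$ and $a_{k+1}>n$. By (3) and Claim 2, this has probability at most
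$$\frac1{1-\rho}\sum_{i>r}C_1e^{-i/C_1}.$$
Fix $r$ so that this bound is at most $1/2$.

For a fixed starting point, $\mathbb P[a_0<n-r]\to1$ as $n\to\infty$. Hence, with probability at least $1/2-o(1)$, the chain comes within distance $r$ of $O(n,z_0)$. From there it hits $O(n,z_0)$ with probability bounded below, by irreducibility. ∎

### 4.2. A trap from exponential growth

To confine the chain near $\{\text{root}\}\times H$ we must overcome the outward drift of the tree, using the growth of $H$. Since $H$ may be amenable, we first find an exponentially decaying measure for which it behaves like a non-amenable graph.

For $A\subseteq H$, let $\partial A$ be the set of vertices of $A$ with a neighbour outside $A$. We write $|x|$ for word length.

**Lemma 4.2.** *If $H$ has exponential growth, then there are a Lipschitz function $V:H\to\mathbb Z$ and constants $\alpha,C>0$ such that $V(x)\ge\alpha|x|-2$ for all $x$, and*
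$$\sum_{x\in A}2^{-V(x)}\le C\sum_{x\in\partial A}2^{-V(x)}\quad\text{for all finite }A\subseteq H.$$

*Proof.* We first construct a random geodesic ray with exponentially small marginals. Such rays are known to exist by work of R. Lyons [Lyo95], and we give a direct argument.

Let $S_n$ be the sphere of radius $n$, and choose $\beta>1$ such that $|S_n|\beta^{-2n}$ is unbounded. This sequence reaches a new maximum at infinitely many $N$. For such $N$ we have $|S_{N-n}|\le\beta^{-2n}|S_N|$ for all $n\le N$.

Fix a geodesic from $1$ to each element of $S_N$, and let $\gamma$ be the one ending at a uniformly random element. If $\gamma_n=x$, then the endpoint lies in $xS_{N-n}$. Therefore
$$\mathbb P[\gamma_n=x]\le\beta^{-2n}.$$
A subsequential limit in law is a random geodesic ray $\gamma$ satisfying this bound for all $n$.

Let $D$ be the degree of $H$ and let $\epsilon=1/(2\beta D)$, so that $\sum_x(\beta\epsilon)^{|x|}\le2$. Define
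$$\nu(x)=\beta^{|x|}\,\mathbb P[\gamma_{|x|}=x],\qquad\pi(x)=\sum_v\nu(v)\,\epsilon^{d(v,x)}.$$
Since $\nu(v)\le\beta^{-|v|}\le\beta^{d(v,x)-|x|}$, we have $0<\pi(x)\le2\beta^{-|x|}$. Also, $\pi\ge\nu$, and $\pi(y)\ge\epsilon\pi(x)$ for adjacent $x,y$. Hence $V=\lfloor-\log_2\pi\rfloor$ is Lipschitz and satisfies the required lower bound.

As $\pi\le2^{-V}\le2\pi$, it remains to bound $\pi(A)$ in terms of $\pi(\partial A)$. If $\gamma$ meets $A$, then its last point in $A$ lies in $\partial A$. Summing a geometric series gives
$$\nu(A)=\mathbb E\sum_n\beta^n1_{\{\gamma_n\in A\}}\le\frac\beta{\beta-1}\,\nu(\partial A).$$

Now split the sum $\pi(A)=\sum_{x\in A}\sum_v\nu(v)\epsilon^{d(v,x)}$ according to whether $v\in A$. The terms with $v\in A$ contribute at most $2\nu(A)$. If $v\notin A$, then $d(v,x)=d(v,y)+d(y,x)$ for some $y\in\partial A$. So these terms contribute at most
$$\sum_{y\in\partial A}\sum_v\nu(v)\epsilon^{d(v,y)}\sum_x\epsilon^{d(y,x)}\le2\pi(\partial A).$$
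Altogether, $\pi(A)\le\big(2+\frac{2\beta}{\beta-1}\big)\pi(\partial A)$. ∎

**Proposition 4.3.** *If $H$ has exponential growth, then $\{\mathrm{root}\}\times H$ is a trap in $T\times H$, for $K=\operatorname{Aut}(T)$.*

*Proof.* Let $V$ be as in Lemma 4.2, with Lipschitz constant $L$, and set $E(t,x)=|t|+V(x)$. We add many edges along the level sets of $E$, as in a Diestel–Leader graph [DL01]. Along these edges the walk will increase $V$, and hence decrease $|t|$.

Call $(t,x)$ and $(t',y)$ *linked* if $x$ and $y$ are adjacent, $E(t,x)=E(t',y)$, and one of $t,t'$ is an ancestor of the other, possibly equal to it. Let $c$ be obtained by adding $N$ to $c_0$ on all linked pairs. This is a $K$-invariant weight.

Let $a=\max\{L,R_0\}$, and suppose that $|t|\ge a$. The number of vertices of $T\times\{y\}$ linked to $(t,x)$ is
$$r(x,y)=\max\{1,2^{V(x)-V(y)}\}$$
if $y$ is adjacent to $x$, and is $r(x,y)=0$ otherwise. The total background weight $b(x,y)$ from $(t,x)$ to $T\times\{y\}$ is also independent of $t$. Write $r(x)=\sum_yr(x,y)$ and $b=\sum_yb(x,y)$. As long as $|t|\ge a$, the $H$-coordinate moves according to
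$$P_N(x,y)=\frac{Nr(x,y)+b(x,y)}{Nr(x)+b}.$$

Let $m(x)=2^{-V(x)}r(x)$, which is a bounded function.

**Claim.** *There is $\rho<1$ such that $P_N$ has norm at most $\rho$ on $\ell^2(H,m)$ for all large $N$.*

*Proof of Claim.* The chain $P_\infty(x,y)=r(x,y)/r(x)$ is reversible with respect to $m$, with conductances $\max\{2^{-V(x)},2^{-V(y)}\}$ on the edges. Since $r(x)$ is bounded, Lemma 4.2 and Cheeger's inequality give $\|P_\infty\|<1$.

The entries of $P_N-P_\infty$ are $O(1/N)$ and vanish unless $d(x,y)\le R_0$. On such pairs $m(x)/m(y)$ is bounded. By the Schur test, $\|P_N-P_\infty\|=O(1/N)$. ∎

Write $w_n=(t_n,x_n)$, and let $\mathcal B$ be the event that $|t_n|\ge a$ for all $n$. We show that $\mathbb P[\mathcal B]=0$ from every starting point, provided that $N$ is large.

By the Claim and (1),
$$\mathbb P[\mathcal B\text{ and }x_n=y]\le P_N^n(x_0,y)\le C_{x_0}\rho^n.$$
Choose $s>0$ with $D^s\rho<1$, where $D$ is the degree of $H$. Summing over $|y|\le sn$ and applying the Borel–Cantelli lemma, we see that almost surely on $\mathcal B$ we have $|x_n|>sn$ for all large $n$. Since $E(t,x)\ge V(x)$, this gives
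$$\liminf_nE(w_n)/n\ge\alpha s\quad\text{almost surely on }\mathcal B.\tag{4}$$

On the other hand, only background edges change $E$. When $|t|\ge a$, such an edge is used with probability at most $b/N$, and it changes $E$ by at most $R_0(1+L)$. By Azuma's inequality,
$$\limsup_nE(w_n)/n\le bR_0(1+L)/N\quad\text{almost surely on }\mathcal B.\tag{5}$$

The constant $\alpha s$ does not depend on $N$. So for large $N$ the bounds (4) and (5) are incompatible, and $\mathbb P[\mathcal B]=0$. The chain therefore comes within distance $a$ of $\{\text{root}\}\times H$ almost surely, and we conclude by irreducibility. ∎

## 5. Probabilistic arguments

In this section $X$ and $K$ are as in Section 3.

### 5.1. Alternating between two weights

**Lemma 5.1.** *For $i=1,2$, let $c_i\ge c_0$ be a $K$-invariant weight, and let $(A^i_n)_n$ be unavoidable for its chain. Then there is a $K$-invariant weight $c\geq c_0$ for whose chain each of the two sequences has an unavoidable subsequence.*

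*Proof.* Let $\delta$ be a constant that works for both sequences.

**Claim.** *If a weight $c'$ differs from $c_i$ on finitely many pairs, then $(A^i_n)_n$ is unavoidable for $c'$ with the same constant $\delta$.*

*Proof of Claim.* Let $F$ be the finite set of vertices belonging to these pairs. We use primes for the chain of $c'$. The two chains can be coupled to agree until they hit $F$, and so the probability $h(y)$ of hitting $F$ from $y$ is the same for both.

Let $g_n(y)$ be the probability that the chain of $c_i$ hits $A_n^i$ from $y$. For every $t$,
$$\mathbb P'[w^x\text{ hits }A^i_n]\ge\mathbb E'[g_n(w^x_t)-h(w^x_t)].$$
As $n\to\infty$, the right-hand side has lower limit at least $\delta-\mathbb E'[h(w_t^x)]$. The last expectation is the probability of visiting $F$ at or after time $t$, which tends to $0$ by transience. ∎

Let $i(k)\in\{1,2\}$ have the parity of $k$. We will choose $0=r_0<r_1<\cdots$ and set
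$$c(x,y)=c_{i(k)}(x,y)\quad\text{when }r_{k-1}<\max\{d(o,x),d(o,y)\}\le r_k.$$
Whatever the radii, this is a $K$-invariant weight with $c\ge c_0$. Its jumps are bounded by some $R$ depending only on $c_1$ and $c_2$.

Suppose that $r_0,\dots,r_{k-1}$ have been chosen, and let $c^{(k)}$ be the weight obtained by taking $r_k=\infty$. By the Claim, there are $n_k>n_{k-1}$ and $t_k$ with the following property. From every $x\in B(o,k)$, the chain of $c^{(k)}$ hits $A^{i(k)}_{n_k}$ within $t_k$ steps with probability at least $\delta/2$.

Choose $r_k>r_{k-1}+k+Rt_k$. Started in $B(o,k)$, the chains of $c$ and $c^{(k)}$ then have the same law for $t_k$ steps. Hence both $(A^1_{n_k})_{k\text{ odd}}$ and $(A^2_{n_k})_{k\text{ even}}$ are unavoidable for $c$. ∎

### 5.2. Symmetry of harmonic functions

**Lemma 5.2.** *Let $Y,Y'$ be as in Assumption 3.3. Let $c$ be a $K$-invariant weight whose chain, from every starting point, almost surely visits both $Y$ and $Y'$ infinitely often. Then every bounded harmonic function $u$ is $K$-invariant.*

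*Proof.* Let $K_r$ be the pointwise stabiliser of $B(o,r)$, which is an open normal subgroup of $K$. Averaging $u$ over $K_r$ gives a bounded harmonic function that agrees with $u$ on $B(o,r)$. Since $r$ is arbitrary, we may assume that $u$ is $K_r$-invariant.

Let $Q=K/K_r$, a finite group. For $x\in X$, define $U(x):Q\to\mathbb R$ by $U(x)(kK_r)=u(kx)$. Each coordinate of $U$ is a bounded harmonic function. So $U(w_n^x)$ converges almost surely to some $\xi:Q\to\mathbb R$, and $\mathbb E[\xi]=U(x)$.

The function $U(y)$ is invariant under right multiplication by the image of $K_y$ in $Q$. As $Q$ has finitely many subgroups, the same image occurs at infinitely many visits to $Y$, and similarly for $Y'$. Thus, almost surely, $\xi$ is right-invariant under the images of $K_y$ and $K_{y'}$ for some $y\in Y$ and $y'\in Y'$.

These images generate $Q$, so $\xi$ is constant on $Q$. Hence so is $U(x)$, which means that $u(kx)=u(x)$ for all $k\in K$. ∎

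### 5.3. Proof of Theorem 3.4

By Proposition 4.1, the sequence $(O(n,z_0))_n$ is unavoidable for some $K$-invariant weight $c_1\ge c_0$. Since $Y'$ is a trap, Lemma 2.4 shows that $(Y'\setminus B(o,n))_n$ is unavoidable for some $K$-invariant weight $c_2\ge c_0$. Let $c$ be given by Lemma 5.1, and let $u$ be a bounded harmonic function for its chain.

By Lemma 2.4 the chain visits $Y$ and $Y'$ infinitely often, so $u$ is $K$-invariant by Lemma 5.2. In particular, $u$ takes a single value $u_n$ on $O(n,z_0)$.

Some subsequence of these orbits is unavoidable for $c$. Pass to a further subsequence along which $u_n$ converges, say to $\ell$. By Lemma 2.4, the chain almost surely hits infinitely many orbits of this subsequence. Therefore $\lim_t u(w_t^x)=\ell$ almost surely, and $u(x)=\ell$ for every $x$. ∎

## 6. Applications

### 6.1. Liouville thickenings

*Proof of Theorem 1.1.* By Lemmas 3.5 and 3.6, $G$ is quasi-isometric to a graph $X$ satisfying Assumption 3.3. Fix a Cayley graph of $G$, and let $f:X\to G$ be a bijective quasi-isometry as in Lemma 2.2. Choose $R_0$ so that $f^{-1}$ sends adjacent vertices to vertices at distance at most $R_0$.

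Let $c\ge c_0$ be given by Theorem 3.4, and join $g,h\in G$ by $c(f^{-1}(g),f^{-1}(h))$ edges. The result is a thickening of the Cayley graph. Its simple random walk is the push-forward of the chain of $c$, and is therefore Liouville. ∎

### 6.2. Subexponential growth

*Proof of Theorem 1.2.* Theorem 1.1 gives (1)⇒(2). The simple random walk on a non-amenable graph is tame, so Lemma 2.2 gives (2)⇒(3).

For (3)⇒(1) we use the counting argument of [GS21, Section 5.2]. Suppose that $H$ has subexponential growth. Push a tame chain on $G$ forward to $T\times H$, and let $R\in\mathbb N$, $A$ and $\rho$ be the constants of the resulting chain. Let $\Sigma=B_T(\text{root},R)\times H$. For every $x=(t,h)$,
$$\mathbb P[w_n^x\in\Sigma]\le A\rho^n\,2^{R+1}|B_H(1,Rn)|,$$
and this probability is zero if $Rn<|t|-R$. The right-hand side is summable in $n$. Hence the probability of ever hitting $\Sigma$ tends to $0$ as $|t|\to\infty$.

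Let $T_0,T_1$ be the two branches of $T$ at the root. The chain cannot pass between $T_0\times H$ and $T_1\times H$ without hitting $\Sigma$. Consider the bounded harmonic function
$$u(x)=\mathbb P[w_n^x\in T_0\times H\text{ for all large }n].$$
It tends to $1$ as $|t|\to\infty$ in $T_0$, and to $0$ as $|t|\to\infty$ in $T_1$. So the chain is not Liouville. ∎

### 6.3. Symmetric spaces

We now prove Theorem 1.3. The Laplace equation of a bi-Lipschitz equivalent metric is a uniformly elliptic equation in divergence form. In rank one, the Dirichlet problem at infinity for such an equation is solvable [Anc87], so the metric is not Liouville.

From now on, $X$ has rank $r\ge2$, and $K$ is the stabiliser of a point $o$ in the identity component of the isometry group.

**Polar coordinates.** The regular set of $X$ is $K/M\times\mathcal C$, where $\mathcal C$ is the open Weyl chamber and $M$ is its centraliser in $K$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, and set $\mu(\lambda)=\min_j\alpha_j(\lambda)$ for $\lambda\in\mathcal C$. By [Hel84, Chapter II], the Laplacian is
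$$\Delta=\operatorname{div}\nabla+\langle b,\nabla\rangle+\sum_{\alpha>0}\sinh^{-2}(\alpha(\lambda))\,\Omega_\alpha .$$
Here $\operatorname{div}$ and $\nabla$ are Euclidean operators in $\lambda$, and $b$ is the logarithmic gradient of the volume density. As $\mu(\lambda)\to\infty$, the vector $b(\lambda)$ tends to $b_\infty\in\mathcal C$, the sum of the positive roots with multiplicities.

The operator $\Omega_\alpha$ is the sum of the squares of an orthonormal basis of the root subspace $\mathfrak k_\alpha\subseteq\operatorname{Lie}(K)$. It is symmetric and non-positive on $L^2(K/M)$, and commutes with $K$. The $\mathfrak k_{\alpha_j}$ and $\operatorname{Lie}(M)$ generate $\operatorname{Lie}(K)$, so only constants are annihilated by all the $\Omega_{\alpha_j}$.

A *coefficient* is a smooth field $A$ of positive definite symmetric matrices on $\mathcal C$, equal to $I$ on $\{\mu\le1\}$, such that $A$, $A^{-1}$ and the first derivatives of $A$ are bounded. Set
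$$L_A=\Delta+\operatorname{div}((A-I)\nabla)+\langle(A-I)b,\nabla\rangle.$$
This is a smooth, $K$-invariant, uniformly elliptic operator in divergence form on $X$. Since $\dim X\ge3$, the solutions of $L_Au=0$ are the harmonic functions of a smooth bi-Lipschitz equivalent metric. It suffices to find $A$ for which all bounded solutions are constant.

We use the following standard facts about the diffusion generated by $L_A$.

- It is non-explosive and transient. It avoids the singular set at positive times, since that set has codimension at least $2$ and $L_A=\Delta$ near it.
- Its radial part $\lambda_t$ is a diffusion with drift $\operatorname{div}A+Ab$.
- By the De Giorgi–Nash–Moser estimates, solutions bounded by $1$ on unit balls have a uniform interior modulus of continuity.
- By the same estimates it is *irreducible*: it hits a ball of given radius at given distance with probability bounded below. It also stays within distance $1$ of its starting point for unit time with probability bounded below.

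Definition 2.3 and Lemma 2.4 apply to this diffusion with the same proof. Below we specify coefficients on $\{\mu\ge2\}$, and interpolate with $I$ using a smooth cut-off.

**Lemma 6.1.** *For each $1\le i\le r$ there are $R$ and a coefficient $A_i$ such that $Y_i=\{\alpha_i\le R\}$ is hit with probability bounded below, uniformly in the starting point.*

*Proof.* Since $r\ge2$, there is a non-zero vector with $\alpha_i=0$ and $\alpha_j>0$ for $j\ne i$. Perturbing it, we find $v$ with $\alpha_i(v)<0$, $\alpha_j(v)>0$ for $j\neq i$, and $\langle v,b_\infty\rangle>0$. By the last inequality there is a constant positive definite matrix $A_i$ with $A_ib_\infty=v$.

For large $R$ and some $\eta>0$, on $\{\mu\ge R\}$ the drift of $\alpha_i(\lambda_t)$ is at most $-\eta$, and the drift of every other $\alpha_j(\lambda_t)$ is at least $\eta$. Hence, if $\mu(\lambda_0)\ge R'$ with $R'$ large, the process leaves $\{\mu>R\}$ through $Y_i$ with probability at least $1/2$. Every point is at bounded distance from $\{\mu\geq R'\}$, so we conclude by irreducibility. ∎

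Let $e=b_\infty/|b_\infty|$.

**Lemma 6.2.** *There is a coefficient $A_0$ for which the sets $\{|\lambda-ne|\le1\}$ form an unavoidable sequence.*

*Proof.* Set $h=\langle\lambda,e\rangle$, $W=\sqrt{1+|\lambda-he|^2}$ and $\zeta=\nabla W$. For small $\epsilon>0$, let
$$A_0=I-\epsilon(e\otimes\zeta+\zeta\otimes e),\qquad L=L_{A_0}.$$
On $\{\mu\ge2\}$ the drift is
$$|b_\infty|(e-\epsilon\zeta)-\epsilon(\operatorname{div}\zeta)e+A_0(b-b_\infty),$$
and $0\le\operatorname{div}\zeta\le r/W$. In particular,
$$LW=\operatorname{div}\zeta-\epsilon|b_\infty||\zeta|^2+O(|b-b_\infty|).$$

Choose $\epsilon$ small and then $R$ large. There is $\eta>0$ such that on $\{\mu\ge R\}$ we have $L\alpha_j\ge\eta$ for all $j$, $Lh\ge\eta$, and $LW\le-\eta$ wherever $W$ is large. Thus, if $\mu(\lambda_0)\geq R'$ with $R'$ large, then with probability at least $1/2$ the process stays in $\{\mu>R\}$ forever and $h\to\infty$. By irreducibility, it suffices to consider such starting points.

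Fix a small $s>0$. On $\{\mu\ge R\}$, the function $L(e^{sW+s^2h})$ is non-positive where $W$ is large, and is $O(e^{s^2h})$ elsewhere. Also, $L(e^{s^2h})\ge s^2\eta e^{s^2h}$. So for some $C$ the function
$$\Psi=(e^{sW}-C)e^{s^2h}$$
satisfies $L\Psi\le0$ on $\{\mu\ge R\}$.

Let $n>h(\lambda_0)$, and let $\tau$ be the first time at which $h=n$ or $\mu=R$. Up to time $\tau$ we have $\Psi\ge-Ce^{s^2n}$, so optional stopping gives
$$\mathbb E\big[e^{sW(\lambda_\tau)};\ h(\lambda_\tau)=n\big]\le C+\Psi(\lambda_0)e^{-s^2n}.$$
Recall that $\mathbb P[h(\lambda_\tau)=n]\ge1/2$. By Markov's inequality, with probability at least $1/4-o(1)$ as $n\to\infty$, the process comes within distance $s^{-1}\log(4C)$ of $ne$. We conclude by irreducibility. ∎

We now alternate cyclically between $A_0,\dots,A_r$ on annuli, interpolating over shells of width $1$. The proof of Lemma 5.1 applies with three changes.

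- In the Claim, finite sets are replaced by compact ones.
- At stage $k$ we consider the first $k$ points of a countable dense set of starting points. The final bound extends to all starting points by equicontinuity of hitting probabilities.
- We choose $r_k$ so that, from these points, the diffusion leaves $B(o,r_k)$ before time $t_k$ with probability at most $\delta/4$.

We obtain a coefficient $A$ whose diffusion almost surely visits every $Y_i$ at arbitrarily large times, and for which a subsequence of the sets in Lemma 6.2 is unavoidable.

Set $s_\alpha(t)=\sinh^{-2}\alpha(\lambda_t)$. After each visit to $Y_i$, the diffusion stays near $Y_i$ for unit time with probability bounded below. Therefore, almost surely,
$$\int^\infty s_{\alpha_i}(t)\,dt=\infty\quad\text{for all }i.\tag{6}$$

The next lemma replaces Lemma 5.2. Its proof follows the classical argument for convergence of products of projections in finite dimension.

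**Lemma 6.3.** *Every bounded solution of $L_Au=0$ is $K$-invariant.*

*Proof.* Let $F$ be a non-trivial isotypic subspace of $L^2(K/M)$. It is finite-dimensional and invariant under each $\Omega_\alpha$. The $F$-component $u_F$ of $u$ is again a bounded solution, and we must show that it vanishes.

Given the radial path, the angular part is a diffusion with generator $\Omega(t)=\sum_\alpha s_\alpha(t)\Omega_\alpha$. Hence, for $\lambda_0\in\mathcal C$,
$$u_F(\cdot,\lambda_0)=\mathbb E[S_t\,u_F(\cdot,\lambda_t)],$$
where the contractions $S_t$ of $F$ satisfy $S_0=I$ and $S_t'=S_t\Omega(t)$. Taking adjoints, it suffices to show that (6) forces every solution of $f_t'=\Omega(t)f_t$ in $F$ to tend to $0$.

Differentiating $|f_t|^2$ shows that $f_t$ is bounded, and that $\int s_\alpha\langle-\Omega_\alpha f_t,f_t\rangle\,dt<\infty$ for every $\alpha$. Let $g$ be an accumulation point of $f_t$, and let $J=\{\alpha:\Omega_\alpha g\ne0\}$. For a small ball $U$ around $g$ we then have
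$$\int s_\alpha(t)\,1_{\{f_t\in U\}}\,dt<\infty\quad\text{for }\alpha\in J.$$
For $\alpha\notin J$ we have $\langle\Omega_\alpha f_t,f_t-g\rangle=\langle\Omega_\alpha(f_t-g),f_t-g\rangle\le0$. So
$$\frac d{dt}|f_t-g|^2\le C\sum_{\alpha\in J}s_\alpha(t).$$

Integrating from late times at which $f_t$ is close to $g$, we see that $f_t$ eventually stays in $U$ and converges to $g$. It follows that $\int s_\alpha<\infty$ for $\alpha\in J$. By (6), $J$ contains no simple root. Hence $g$ is constant, and since $g\in F$ we get $g=0$. ∎

*End of the proof of Theorem 1.3.* Let $u$ be a bounded solution, which by Lemma 6.3 is a function of $\lambda$. Pass to an unavoidable subsequence of the sets $\{|\lambda-ne|\le1\}$ along which $u(ne)$ converges, say to $\ell$. By irreducibility, the subsequence remains unavoidable when the radius $1$ is replaced by any $\gamma>0$. By Lemma 2.4 and the uniform continuity of $u$, the limit of $u(\lambda_t)$ is almost surely $\ell$. Hence $u\equiv\ell$. ∎

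## References

[Anc87] A. Ancona, *Negatively curved manifolds, elliptic operators, and the Martin boundary*, Ann. of Math. 125 (1987).

[Ben91] I. Benjamini, *Instability of the Liouville property for quasi-isometric graphs and manifolds of polynomial volume growth*, J. Theoret. Probab. 4 (1991).

[Ben13] I. Benjamini, *Coarse Geometry and Randomness*, Lecture Notes in Math. 2100, Springer, 2013.

[BC96] I. Benjamini and J. Cao, *Examples of simply-connected Liouville manifolds with positive spectrum*, Differential Geom. Appl. 6 (1996).

[BK10] I. Benjamini and G. Kozma, *Nonamenable Liouville graphs*, arXiv:1010.3365.

[BM00] M. Burger and S. Mozes, *Lattices in product of trees*, Publ. Math. IHÉS 92 (2000).

[DL01] R. Diestel and I. Leader, *A conjecture concerning a limit of non-Cayley graphs*, J. Algebraic Combin. 14 (2001).

[Fur63] H. Furstenberg, *A Poisson formula for semi-simple Lie groups*, Ann. of Math. 77 (1963).

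[GHPS23] A. Goldsborough, M. Hagen, H. Petyt and A. Sisto, with an appendix by J. Russell, *Induced quasi-isometries of hyperbolic spaces, Markov chains, and acylindrical hyperbolicity*, arXiv:2309.07013.

[GS21] A. Goldsborough and A. Sisto, *Markov chains on hyperbolic-like groups and quasi-isometries*, arXiv preprint, 2021.

[Gou15] A. Gournay, *Boundary values, random walks and $\ell^p$-cohomology in degree one*, Groups Geom. Dyn. 9 (2015), arXiv:1303.4091.

[Hel84] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[KV83] V. Kaimanovich and A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).

[Lyo87] T. Lyons, *Instability of the Liouville property for quasi-isometric Riemannian manifolds and reversible Markov chains*, J. Differential Geom. 26 (1987).

[Lyo95] R. Lyons, *Random walks and the growth of groups*, C. R. Acad. Sci. Paris 320 (1995).

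[Mac95] I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford University Press, 1995.

[Why99] K. Whyte, *Amenability, bilipschitz equivalence, and the von Neumann conjecture*, Duke Math. J. 99 (1999).

[Woe00] W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge University Press, 2000.
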